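\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\di}{\partial}
\newcommand{\ot}{\otimes}
\newcommand{\wh}{\widehat}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\cyc}{\mathrm{cyc}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
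\newtheorem*{thmb}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{\Large\bf A Cartan--Killing theorem for principal $\Wc$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We define a Killing form for freely generated vertex operator algebras whose
$C_2$-algebra is Poisson commutative. If this form is nondegenerate, then the
vertex algebra is a tensor product of a Heisenberg algebra, principal
$\Wc$-algebras at noncritical levels, and members of a list of at most ten
sporadic algebras. With no assumption on the Killing form, we prove that a simple
vertex operator algebra freely generated in weights $2$ and $m\geqslant 3$ is a
principal $\Wc$-algebra of rank two or one of at most six algebras with $m=5,8,12$.

\medskip
{\it Mathematics Subject Classification 2020}: 17B69

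\medskip
{\it Key words}: vertex algebra, W-algebra, Coxeter group, Miura transformation
\end{abstract}

\section{Introduction}

Let $\g$ be a simple complex Lie algebra with Cartan subalgebra $\h$ and Weyl group
$W$. For $k\ne-h^\vee$ the {\em principal $\Wc$-algebra} $\Wc^k(\g)$ is a vertex
operator algebra freely generated by fields whose weights are the degrees of $W$.
The quantum Miura transformation embeds it into the Heisenberg vertex algebra of $\h$;
see \cite[Ch.~15]{fb}. In type $A$ the generators go back to Fateev and Lukyanov
\cite{fl}. Arakawa and Molev \cite{am} obtained them, along with their rectangular
analogues, from a column-determinant. These constructions start from a Lie algebra.
The classification problem for $\Wc$-algebras asks, conversely, which vertex algebras
with such generators exist and whether they must come from Lie algebras; see \cite{bs}.

The problem has been approached in three ways. The Jacobi identities were solved
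directly for generators of small weights \cite{bfk}, \cite{b}, \cite{kw}. For two
generators of weights $2$ and $m$ this reached $m=11$ \cite{ehh}. Bowcock and Watts
\cite{bw} attached a Lie algebra to any family of $\Wc$-algebras with a suitable
classical limit; see also \cite{fort}. Finally, algebras with generators of weights
$2,3,\dots,N$ or $2,4,\dots,2N$ are, under some hypotheses, quotients of universal
two-parameter algebras \cite{kl}, \cite{l}.

In this paper we consider a single vertex operator algebra $V$, freely generated by
finitely many even fields of arbitrary weights. Its central charge is any complex number,
and we assume neither a classical limit nor unitarity. We do suppose that the
Poisson bracket of $R=V/C_2(V)$ is zero, and then call $V$ {\em Poisson commutative}.
This holds if the Zhu algebra is commutative. It is automatic if all the
generators have even weights, or if there are two generators and one of them is the
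conformal vector. For such $V$, the trace of the leading term of $a_{(0)}$ defines a
Laplace operator on $R$. From it we build a bilinear form \eqref{kill}, which we call
the {\em Killing form} of $V$.

\begin{thma}
A Poisson commutative freely generated vertex operator algebra has a nondegenerate
Killing form if and only if it is a tensor product of algebras of the following kinds:
Heisenberg algebras, principal $\Wc$-algebras $\Wc^k(\g)$ with $k\ne-h^\vee$, and
sporadic algebras. There are at most ten sporadic algebras, namely at most two for each of
the sets of weights
\[
(2,5),\qquad(2,8),\qquad(2,12),\qquad(2,6,10),\qquad(2,12,20,30).
\]
\end{thma}

For two generators we show that the condition on the Killing form follows from simplicity.

\begin{thmb}
Let $V$ be a simple vertex operator algebra of central charge $c$, freely generated by two
elements of weights $2$ and $m\geqslant3$. Then either $m=3,4,6$ and $V\cong\Wc^k(\g)$
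with $\g$ of type $A_2,B_2,G_2$ respectively, or $(m,c)$ is one of the pairs
\[
(5,\ 134\pm60\sqrt5),\qquad(8,\ 350\pm252\sqrt2),\qquad(12,\ 806\pm468\sqrt3).
\]
Each of these six pairs corresponds to at most one algebra.
\end{thmb}

We do not prove that the sporadic algebras exist. For $m=5$ and $m=8$ our central charges
agree with the irrational solutions of the Jacobi identities found in \cite{bfk}, \cite{b},
\cite{kw}. Some condition like the one in Theorem~A is needed; see Example~\ref{ex:deg}.

In Section~\ref{sec:weyl} we recover a finite Coxeter group $W$ from $V$. In
Sections~\ref{sec:coh} and~\ref{sec:ci} we show that $V$ is determined by $W$ and by one
Virasoro central charge for each conjugacy class of reflections. In Section~\ref{sec:dih}
we use local Miura transformations to find the possible values of these charges, which proves
Theorem~A. Theorem~B is proved in Section~\ref{sec:two}.

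\section{The Killing form and the Weyl group}\label{sec:weyl}

Our vertex operator algebras are purely even and have the form
$V=\bigoplus_{n\geqslant0}V_n$ with $V_0=\CC|0\rangle$. We write $L$ for the conformal
vector and $\di$ for the translation operator. Isomorphisms are those of graded vertex
algebras. We suppose that $V$ is {\em freely generated} \cite{dk} by $u^1,\dots,u^r$ of weights
$d_1,\dots,d_r$, so that the ordered monomials in the $\di^nu^i$ form a basis. We use the
calculus of $\la$-brackets as in \cite{dk}.

The term $F^p$ of the Li filtration \cite{li:av} is spanned by the ordered monomials with at
least $p$ derivatives. The algebra $A=\gr V$ consists of the differential polynomials in the
$u^i$. It is graded by the number of derivatives, which we call the {\em order}, and
we give $\la$ order one as well. We have $A_0=R=\CC[u^1,\dots,u^r]$, and $A_1$ is the module
$\Omega$ of differentials of $R$, with $da=\di a$. The image in $R$ of an element of $V$ is
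its {\em symbol}.

From now on $V$ is Poisson commutative. Then the usual Poisson vertex bracket of $A$
vanishes, so that
\begin{equation}\label{filt}
\di F^p\subset F^{p+1},\qquad {:}F^pF^q{:}\subset F^{p+q},\qquad
[F^p{}_\la F^q]\ \text{ has order}\ \geqslant p+q+1.
\end{equation}
The terms of order $p+q+1$ define a new Poisson vertex bracket on $A$, since the integral
terms in the Wick formulas have higher order. For $a,b\in R$ it has the form
\[
\{a_\la b\}=g(a,b)\,\la+H_a(db),
\]
where $g$ is a symmetric biderivation and $H_a$ is an $R$-linear endomorphism of $\Omega$.
We also view $g$ as an $R$-bilinear form on $\Omega$. Let $E$ be the weight operator on $R$.
Then $g(L,a)=Ea$ and $H_L=1$.

Set $\Delta a=\operatorname{tr}H_a$. The Leibniz rule gives
$\Delta(ab)=a\Delta b+b\Delta a+2g(a,b)$, so $\Delta$ is a differential operator. It lowers
weights by $2$. Put $\langle a\rangle=(e^{\Delta/2}a)(0)$ and define the {\em Killing form} by
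\begin{equation}\label{kill}
\Omega\times\Omega\to\CC,\qquad(\omega,\omega')\mapsto\big\langle g(\omega,\omega')\big\rangle.
\end{equation}
It is nondegenerate exactly when $\det g\ne0$ and the form $\langle ab\rangle$ on $R$ is
nondegenerate.

Let $W$ be a finite real reflection group and $\h$ the complexification of the Euclidean
space on which it acts. We allow $W$ to be reducible and to have fixed vectors. We say that $V$
has {\em type} $(\h,W)$ if $R$ is identified with the graded algebra $\CC[\h]^W$ so
that the bracket is the restriction of $\{x_i{}_\la x_j\}=\de_{ij}\la$, where the $x_i$ are
orthonormal coordinates.

\begin{thm}\label{thm:weyl}
The Killing form of $V$ is nondegenerate if and only if $V$ has type $(\h,W)$ for some
finite real reflection group $W$.
\end{thm}

\begin{proof}
If $V$ has type $(\h,W)$, then $\Delta$ is the ordinary Laplacian and $\langle\ \rangle$ is
the Gaussian integral. So \eqref{kill} is positive definite on real forms.

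Conversely, let the Killing form be nondegenerate. By the Dubrovin--Novikov theorem \cite{dn},
near a point where $\det g\ne0$ there are holomorphic coordinates with
$\{x_i{}_\la x_j\}=\de_{ij}\la$. In these coordinates $H_a$ is the Hessian of $a$ and
$\Delta=\sum\di_i^2$. Since $H_L=1$ and $g(L,L)=2L$, after a translation we have
$L=\frac12\sum x_i^2$ and $E=\sum x_i\di_i$.

Put $N=E-\Delta=e^{-\Delta/2}Ee^{\Delta/2}$. Its eigenspaces are $R^{(n)}=e^{-\Delta/2}R_n$,
and $\langle Na\rangle=0$. We claim that $N$ is self-adjoint. Let $N_1$ act on a form
$\omega=\sum\omega_i\,dx_i$ by applying $N+1$ to each $\omega_i$. It preserves $\Omega$, because
\[
\Delta(a\,db)=(\Delta a)\,db+a\,d\Delta b+2H_b(da).
\]
It is bijective on $\Omega$, being triangular with positive eigenvalues. The operator
$d^*\omega=\sum(x_i-\di_i)\omega_i$ satisfies $d^*(a\,db)=aNb-g(a,b)$ and $d^*N_1=Nd^*$. Hence
$\langle d^*\Omega\rangle=0$. Thus $\langle aNb\rangle=\langle g(a,b)\rangle$, which is symmetric.

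The spaces $R^{(n)}$ are therefore mutually orthogonal and nondegenerate. Multiplication by
$a\in R_d$ is self-adjoint and takes $R^{(n)}$ into the sum of the $R^{(j)}$ with
$j\leqslant n+d$. So only the terms with $|j-n|\leqslant d$ occur, and
\[
\prod_{j=-d}^{d}(\ad N-j)(a)=0
\]
as a differential operator. Its part of order $2d+1$ shows that all partial derivatives of $a$
of order $2d+1$ vanish. Hence $a$ is a polynomial in the $x_i$, and $R$ is a graded subalgebra
of $\CC[\h]$, where $\h=\CC^r$.

Let $W$ be the group of orthogonal transformations fixing $R$ pointwise. The map
$u:\h\to\operatorname{Spec}R$ is generically a local isometry. Two points of a generic fibre
are thus related by a local isometry preserving $u$. It is affine and preserves $L$, so it
belongs to $W$. Therefore $W$ is finite and $\CC(\h)^W$ is the field of fractions of $R$.

The Gaussian form on $\CC[\h]$ is nondegenerate on each $R^{(n)}$, so
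$\CC[\h]=R\oplus R^\perp$ as $R$-modules. If $f\in\CC[\h]^W$, then $bf\in R$ for some nonzero
$b\in R$, and so the component of $f$ in $R^\perp$ is zero. Thus $R=\CC[\h]^W$. By the
Shephard--Todd theorem $W$ is generated by reflections. As a finite subgroup of
${\rm O}(r,\CC)$, it is conjugate to a real one.
\end{proof}

The use of $R\oplus R^\perp$ follows the treatment of real Laplacian algebras by Mendes and
Radeschi \cite{mr}. The statement can be compared with Hertling's characterization of the
orbit spaces $\h/W$ among Frobenius manifolds \cite{h}.

Let $\pi(\h)$ be the Heisenberg vertex algebra, with generators $J_i$ and
$[J_i{}_\la J_j]=\de_{ij}\la$. Combined with Theorem~A, the next corollary is a converse to the
Fateev--Lukyanov construction.

\begin{cor}
Let $V\subset\pi(\h)$ contain a conformal vector of $\pi(\h)$ and be freely generated by
$\dim\h$ homogeneous elements whose symbols in $\CC[\h]$ have no common zero except the origin.
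Then $V$ is Poisson commutative and its Killing form is nondegenerate.
\end{cor}

\begin{proof}
The map $R\to\CC[\h]$ is injective and finite, and it respects the brackets. As above, the
field of fractions of $R$ is $\CC(\h)^W$. Since $R$ is normal, $R=\CC[\h]^W$.
\end{proof}

\section{Poisson cohomology}\label{sec:coh}

Fix $(\h,W)$ and put $X=\h/W\cong\CC^r$. Let $\Ac=\bigoplus\Ac_n$ be the sheaf on $X$ of
differential polynomials with holomorphic coefficients, graded by order. Each $\Ac_n$ is a free
$\Oc_X$-module of finite rank. We use the variational Poisson complex; see \cite{bdk}, \cite{lz}.
Its cochains of degrees $0,1,2$ are local functionals, evolutionary vector fields and
skew-symmetric $\la$-brackets. The differential raises the order by one. It takes a functional
with variational derivative $\xi$ to $P\xi$, where
\[
(P\xi)^j=\sum_i\{u^i{}_\di u^j\}_{\to}\,\xi_i,
\]
and it takes a vector field $Y$ to $\de Y(a,b)=\{Ya_\la b\}+\{a_\la Yb\}-Y\{a_\la b\}$.

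The {\em rank} of a point is the rank of its stabilizer in $W$. Let $X'\subset X''$ be the sets
of points of rank at most $1$ and at most $2$. For a reflection $s$ with mirror $\h^s$ and unit
normal $\al$, put $v=\frac12(\al,x)^2$. Near a point of rank one on $\h^s$, the function $v$ and
orthonormal coordinates $y_i$ along the mirror are coordinates on $X$. Their nonzero brackets are
$\{v_\la v\}=(\di+2\la)v$ and $\{y_i{}_\la y_i\}=\la$. For a $2$-cochain $Q$ of order $3$, let
$c_s(Q)$ be $12$ times the coefficient of $\la^3$ in $Q(v,v)$, restricted to the mirror.

\begin{lem}\label{lem:loc}
Consider germs of cochains at a point of $X'$. Every $1$-cocycle of positive order is a
coboundary. So is every $2$-cocycle $Q$ of order $n\geqslant2$, unless $n=3$ and the point lies
on a mirror $\h^s$. In that case $c_s(Q)$ is constant, and $Q$ is a coboundary if and only if
$c_s(Q)=0$.
\end{lem}

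At points of rank zero this is the theorem of \cite{dms}, \cite{g}. The homotopy used below is
of the kind employed in \cite{bdk}.

\begin{proof}
The complex is $\wh\Ac/\di\wh\Ac$, where $\wh\Ac$ is obtained by adjoining odd differential
variables $\theta,\theta_i$ dual to $v,y_i$. The differential comes from the derivation of
$\wh\Ac$ which commutes with $\di$ and is given by
\[
\de v=2v\theta'+v'\theta,\qquad\de\theta=\theta\theta',\qquad\de y_i=\theta_i',\qquad\de\theta_i=0.
\]
At a point of rank zero omit $v$ and $\theta$. Centre the coordinates at the point. The
anticommutator of $\de$ with $\di/\di\theta'$ is the grading in which $v^{(n)}$ and
$\theta^{(n)}$ have degrees $n+2$ and $n-1$. Its anticommutator with
$\sum(n+1)\,y_i^{(n)}\di/\di\theta_i^{(n+1)}$ is the grading in which $y_i^{(n)}$ and
$\theta_i^{(n)}$ have degrees $n+1$ and $n$. Each grading operator is invertible on convergent
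series with no component of degree zero. So the cohomology of $\wh\Ac$ is that of
\[
\Lambda(\theta_i)\ot\operatorname{span}\{1,\ \theta',\ \theta\theta'',\ \theta\theta'\theta''\},
\qquad\de\theta'=\theta\theta'',
\]
and it equals $\Lambda(\theta_i)\ot\operatorname{span}\{1,\theta\theta'\theta''\}$.

For $p\geqslant1$ we have, in each order, an exact sequence
$H^p(\wh\Ac)\to H^p(\wh\Ac/\di\wh\Ac)\to H^{p+1}(\wh\Ac)$. It gives the stated vanishing, and
shows that in the remaining case $H^2$ has dimension at most one. Now $c_s$ vanishes on
coboundaries, because $g(v,\cdot)$ is divisible by $v$, and it equals $1$ on the Virasoro cocycle
$Q(v,v)=\la^3/12$.
\end{proof}

The points of rank one on a mirror form a connected set. So for a global cocycle, $c_s(Q)$ is a
number, which depends only on the conjugacy class of $s$.

\begin{thm}\label{thm:coh}
Consider cochains with polynomial coefficients.
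\begin{enumerate}
\item[\rm(i)] A $2$-cocycle $Q$ of order $n\geqslant2$ is a coboundary if $n\ne3$, or if $n=3$ and
$c_s(Q)=0$ for all $s$.
\item[\rm(ii)] A $1$-cocycle of positive order which preserves weights is zero.
\end{enumerate}
\end{thm}

Before the proof we examine the points of rank two. Let $j:X'\to X''$ be the inclusion.

\begin{lem}\label{lem:inj}
The operator $P$ is injective on the sheaf $R^1j_*\Ac^{\,r}$.
\end{lem}

\begin{proof}
The stabilizer of a point of rank two is a dihedral group $I_2(m)$ with $m\geqslant2$. Use its
basic invariants $\ell,w$ and linear coordinates $y_i$ along the stratum. The stalk of $R^1j_*\Oc$
consists of Laurent series $\sum_{p,q\geqslant1}c_{pq}(y)\,\ell^{-p}w^{-q}$. The operator $P$ is block
diagonal. It has a block $\di$ for each $y_i$, and for $m\geqslant3$ the remaining block is
\[
(\xi,\eta)\mapsto\Big(2\ell\xi'+\ell'\xi+mw\eta'+(m-1)w'\eta,\quad
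mw\xi'+w'\xi+2G\eta'+G'\eta\Big),
\]
with $G$ proportional to $\ell^{m-1}$. For $m=2$ we can choose $\ell,w$ so that there are two
blocks $2\ell\di+\ell'$ and $2w\di+w'$. Every block is homogeneous, after a shift of the degree of
$\eta$, for the grading $\deg\ell^{(n)}=2$, $\deg w^{(n)}=m$, $\deg y_i^{(n)}=0$. So it suffices to
consider homogeneous elements of a fixed order, and these have only finitely many terms $c_{pq}$.

Take the terms with the largest $p+q$. On these $\di$ acts as $\ell'\di_\ell+w'\di_w$, and the
terms with $G$ do not contribute. Among them take the terms with the largest $q$. The operator
$mw\di+\kappa w'$ multiplies these by $(\kappa-mq)w'$, which is nonzero for $\kappa=1$ and for
$\kappa=m-1$. For an element of the kernel, the second component thus shows that $\xi$ has no
leading terms, and then the first shows the same for $\eta$. The other blocks are treated in the same way.
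\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coh}]
In flat coordinates $P=\di$. So the kernel of $P$ on $X'$ is the sheaf $\Kc$ of $1$-forms whose
pullback to $\h$ has constant coefficients. The preimage $\h'$ of $X'$ has a complement of real
codimension at least $4$. Hence $H^p(X',\Kc)=H^p(\h',\h^*)^W=0$ for $p=1,2$.

(ii) By Lemma~\ref{lem:loc} and the vanishing of $H^1(X',\Kc)$, the cocycle equals $P\xi$ on $X'$.
By Hartogs' theorem $\xi$ extends to $X$, and we may take $\xi_i$ homogeneous of weight $1-d_i$.
Then $\xi$ is the differential of a linear invariant, so $P\xi=0$.

(i) By Lemma~\ref{lem:loc}, $Q=\de Y_a$ on the members of an open cover of $X'$. By the same lemma
and the vanishing of $H^2(X',\Kc)$, we may refine the cover and adjust the $Y_a$ so that
$Y_a-Y_b=P\xi_{ab}$, where $(\xi_{ab})$ is a \v Cech cocycle consisting of variational derivatives. Its class in
$H^1(X',\Ac_{n-2}^{\,r})$ is killed by $P$. By Lemma~\ref{lem:inj} and the Leray sequence, this class
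comes from $H^1(X'',\Ac^{\,r}_{n-2})$. The latter group is zero, because removing an analytic subset
of codimension at least three from a complex manifold does not change $H^1(\Oc)$ \cite{s}. Therefore
$\xi_{ab}=\eta_a-\eta_b$.

Let $d$ be the differential of the variational complex. This complex is exact on star-shaped domains, by a
homotopy which preserves the order \cite[Sec.~5.4]{o}. The forms $d\eta_a$ agree on overlaps and extend
to $X$, so they equal $d\zeta$ for a global $\zeta$. Then $\eta_a-\zeta$ is locally a variational
derivative. The fields $Y_a-P(\eta_a-\zeta)$ glue to a field $Y$ on $X'$ with $\de Y=Q$. It extends to
$X$, and we keep only the finitely many weight components of $Y$ that contribute to $Q$.
\end{proof}

\section{Central invariants}\label{sec:ci}

For a graded vertex algebra $V$ write $\wh V=\prod_nV_n$. In this and the other completions below,
$\la$-brackets are power series in $\la$, and the usual identities hold by continuity.

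Let $B$ be a vertex algebra, possibly completed, with a complete filtration satisfying \eqref{filt}. Let
$\vp_0:\gr V\to\gr B$ be a homomorphism of Poisson vertex algebras preserving orders. Choose $b^i\in B$
with symbols $\vp_0(u^i)$, and define a linear map $\vp:V\to B$ by substituting the $b^i$ into ordered
monomials. We call $[\vp a_\la\vp b]-\vp[a_\la b]$ the {\em defect}, and say that $\vp$ is
{\em $n$-approximate} if the defect has order at least $n$ on the generators. Every such $\vp$ is
$2$-approximate.

\begin{lem}\label{lem:lift}
Let $\vp$ be $n$-approximate, $n\geqslant2$. The defect has order at least $p+q+n$ on $F^p\times F^q$,
and its terms of this order form a $2$-cocycle $Q$ with values in $\gr B$. Replacing $b^i$ by $b^i+Y^i$
with $Y^i\in F^{n-1}B$ replaces $Q$ by $Q+\de Y$. If the defect vanishes on the generators, then $\vp$ is a
homomorphism.
\end{lem}

\begin{proof}
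By the relative order of an expression we mean the excess of its order over the total order of its
arguments, with $\di$ counted among them. Let $l$ be the least relative order of the defect. Let $e$ be the
least relative order of the failure of $\vp$ to commute with $\di$ and with the normally ordered product.

Products and derivatives of ordered monomials are reordered by quasi-commutativity and
quasi-associativity, in the same way in $V$ and in $B$. Each correction term contains a bracket integrated
in $\la$ and has relative order at least $2$. Hence $e\geqslant\min(l+1,e+2)$. The Wick formulas express
the bracket of two monomials through terms with one bracket of generators and integrals of double
brackets. Hence $l\geqslant\min(n,e+1,l+2)$. It follows that $e\geqslant l+1$ and $l\geqslant n$, also for
$n=\infty$.

Since $e>n$, the leading term $Q$ is sesquilinear and satisfies the Leibniz rule. The difference between
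the Jacobi identities in $B$ and $V$ is $\de Q$ in relative order $n+1$. Finally, the terms of the new
defect which are linear in $Y$ give $\de Y$, and the other new terms have order at least $2n-1>n$.
\end{proof}

From now on $V$ has type $(\h,W)$. Let $W_x$ be the stabilizer of $x\in\h$.

\begin{prop}\label{prop:res}
{\rm(i)} For every $x\in\h$ there are a vertex operator algebra $V_x$ of type $(\h,W_x)$ and a homomorphism
$\mu_x:V\to\wh V_x$ which acts on symbols by $a\mapsto a(x+\cdot\,)$.

{\rm(ii)} If $\h=\h_0\oplus\h_1$ is an orthogonal sum and $W$ fixes $\h_1$ pointwise, then
$V\cong V'\ot\pi(\h_1)$ with $V'$ of type $(\h_0,W)$.
\end{prop}

\begin{proof}
(ii) Let $y\in V_1$. The derivation $y_{(0)}$ preserves weights and raises the filtration. Its leading term
is a $1$-cocycle, so $y_{(0)}=0$ by Theorem~\ref{thm:coh}(ii). Thus $\h_1^*\subset V_1$ generates a Heisenberg
algebra whose zero modes vanish, and $V$ is the tensor product of this algebra and its commutant $V'$. The
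symbols of $V'$ are killed by $g(\h_1^*,\cdot)$, so they form $\CC[\h_0]^W$.

(i) Give $\di^n(u^i-u^i(x))$ degree $n+1$, and let $G^p$ be the span of the ordered monomials in these
elements of degree at least $p$. Every term of a bracket of generators has order at least one. Reordering
therefore gives $G^p{}_{(n)}G^q\subset G^{p+q-n-1}$, so the operations extend to $B=\varprojlim V/G^p$.
The algebra $\gr B$ consists of the differential polynomials over the completion of $R$ at $x$, which is
$\CC[[\h]]^{W_x}$. Let $v^i\in B$ lift basic invariants of $W_x$, of degrees $e_i$. The ordered monomials
in the $\di^nv^i$ form a topological basis of $B$, and Lemma~\ref{lem:lift} applies to $B$ and these
generators.

Write $[v^i{}_\la v^j]=\sum_{n\geqslant1}P^{ij}_n$ in this basis, with $P_n$ of order $n$. Give $\di^nv^i$ weight
$e_i+n$ and $\la$ weight $1$. Let $P_{n,q}^{ij}$ be the component of weight $e_i+e_j-1+q$. We want to arrange
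$P_n=P_{n,0}$ for all $n$. This holds for $n=1$; suppose it holds in orders less than $n$.

For $t\in\CC^*$ let $B^t$ be $B$ with translation operator $t\di$ and bracket $t^{-1}[a_{\la/t}b]$. The
substitution $v^i\mapsto t^{e_i}v^i$ is an $n$-approximate map $B\to B^t$. After the same rescaling of
$\gr B$, its cocycle is $\sum_q(t^{-q}-1)P_{n,q}$. So each $P_{n,q}$ with $q\ne0$ is a polynomial cocycle for
$(\h,W_x)$. Also $c_s(P_{3,q})=0$, since it is both constant and homogeneous of degree $q$. By
Theorem~\ref{thm:coh} and Lemma~\ref{lem:lift}, these components are removed by adding elements of $F^{n-1}B$
to the $v^i$. This process converges. In the limit the ordered monomials span a graded vertex algebra $V_x$
with $B=\wh V_x$.

Let $L_x$ be the component of weight two of the image of $L$. Then $(L_x)_{(0)}=\di$. Hence the difference
between $(L_x)_{(1)}$ and the weight operator is a derivation. It preserves weights and vanishes on symbols,
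so it is zero by Theorem~\ref{thm:coh}(ii). Thus $L_x$ is a conformal vector.
\end{proof}

In particular, for a point $x\in\h^s$ of rank one we get $V_x\cong\Vir^c\ot\pi(\h^s)$, where $\Vir^c$ is a
universal Virasoro vertex algebra. We now characterize $c$ intrinsically.

\begin{lem}\label{lem:c}
There is a unique number $c=c_s(V)$ with the following property. Let $a_1,\dots,a_{r-1}$ and $b$ be elements
of $V$ such that the symbol of $b$ equals $fv$ with $f\in\CC[\h]$. Then, after taking symbols,
\begin{equation}\label{det}
\det\begin{bmatrix}cf^2-2\,b_{(3)}b&3\,a_{j(2)}b\\ a_{i(2)}b&a_{i(1)}a_j\end{bmatrix}=0
\qquad\text{on }\h^s.
\end{equation}
For $V=\Vir^c\ot\pi(\h^s)$ this number is $c$.
\end{lem}

\begin{proof}
Uniqueness holds because $f$ and $\det[g(a_i,a_j)]$ can be made nonzero on $\h^s$.

Let $V=\Vir^c\ot\pi(\h^s)$, with Virasoro generator $v$. We have $b=f(0)v+\di z_0$ modulo weights at least $3$,
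and $a_i=\text{const}+z_i$ modulo weights at least $2$, where $z_0,\dots,z_{r-1}\in V_1$. At the origin the
matrix is
\[
\begin{bmatrix}12(z_0,z_0)&6(z_0,z_j)\\2(z_i,z_0)&(z_i,z_j)\end{bmatrix}.
\]
It is singular since $\dim V_1=r-1$. The automorphisms shifting the Heisenberg generators by constants give
\eqref{det} on the whole mirror. By continuity \eqref{det} holds in the completion of this algebra. For an
arbitrary $V$ we pull it back along $\mu_x$, where $x\in\h^s$ has rank one.
\end{proof}

We call the $c_s(V)$ the {\em central invariants} of $V$, borrowing the term from the theory of bihamiltonian
structures \cite{dlz}. They depend only on the conjugacy class of $s$.

Suppose that $V'$ has type $(\h,W')$ with $s\in W'\subset W_x$. Let $\vp:V\to\wh{V'}$ be a $3$-approximate map
acting on symbols by $a\mapsto a(x+\cdot\,)$, with cocycle $Q$. Then $\vp$ preserves the symbols of first and
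second products, and on the mirror it changes the symbol of $2\,b_{(3)}b$ by $f^2c_s(Q)$. So \eqref{det} gives
\begin{equation}\label{diff}
c_s(V')-c_s(V)=c_s(Q).
\end{equation}
In particular $c_s(V_x)=c_s(V)$ for $s\in W_x$. By tensoring the maps $\mu_x$ we also see that the central
invariants of a tensor product are those of its factors.

\begin{thm}\label{thm:uniq}
Two vertex operator algebras of type $(\h,W)$ with the same central invariants are isomorphic.
\end{thm}

\begin{proof}
Start with any weight-preserving $\vp:V\to V'$ inducing the identity on $A$. By Lemma~\ref{lem:lift},
Theorem~\ref{thm:coh} and \eqref{diff}, we can remove its defect order by order, using homogeneous corrections.
The result is a homomorphism which is bijective on the associated graded algebras.
\end{proof}

\begin{example}\label{ex:w}
Put $c(t)=13-6t-6t^{-1}$ and let $k\ne-h^\vee$. The Miura transformation $\Wc^k(\g)\to\pi(\h)$ is injective and
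induces the inclusion $\CC[\h]^W\subset\CC[\h]$ on symbols \cite{a}. For each simple root $\al_i$ its image lies in
$\Vir^{c(t_i)}\ot\pi(\al_i^\perp)$, where $t_i=2(k+h^\vee)/(\al_i,\al_i)$. This is proved in \cite[Sec.~15.4]{fb} for
generic $k$ and follows for the other levels by continuity. Thus $\Wc^k(\g)$ has type $(\h,W)$, and its central
invariants are the $c(t_i)$.
\end{example}

\section{Dihedral groups}\label{sec:dih}

Now let $\dim\h=2$ and $W=I_2(m)$ with $m\geqslant4$. There is one central invariant $c_1$ if $m$ is odd, and there
are two, $c_1$ and $c_2$, if $m$ is even. Let $c$ be the central charge of $V$.

\begin{thm}\label{thm:dih}
Either $m\in\{4,6\}$ and $(c_1,c_2)=\big(c(t),c(mt/2)\big)$ for some $t\in\CC^*$, or one of the following holds,
with the same sign throughout a row:
\[
\begin{array}{lll}
m=5,&c_1=13\pm6\sqrt5,&c=134\pm60\sqrt5,\\
m=8,&\{c_1,c_2\}=\{13\pm9\sqrt2,\ 13\pm12\sqrt2\},&c=350\pm252\sqrt2,\\
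m=12,&\{c_1,c_2\}=\{10\pm9\sqrt3,\ 16\pm9\sqrt3\},&c=806\pm468\sqrt3.
\end{array}
\]
\end{thm}

Before proving this, we deduce our first main result.

\begin{proof}[Proof of Theorem A]
By Theorem~\ref{thm:weyl} we have to classify the algebras of type $(\h,W)$. Suppose that $\h=\h_1\oplus\h_2$ and
$W=W_1\times W_2$. Proposition~\ref{prop:res}, applied at a regular point of $\h_2$, gives an algebra $V^1$ of type
$(\h_1,W_1)$ with $c_s(V^1)=c_s(V)$ for $s\in W_1$. We get $V^2$ in the same way, and $V\cong V^1\ot V^2$ by
Theorem~\ref{thm:uniq}. The trivial group gives a Heisenberg algebra. So let $W$ be nontrivial and irreducible on $\h$.

In types $A,D,E$ there is one class of reflections, and $c(t)$ takes every complex value. In types $B_r,F_4,G_2$ there
are two classes, and both meet a stabilizer of type $I_2(4)$ or $I_2(6)$. By Proposition~\ref{prop:res} and
Theorem~\ref{thm:dih}, the two invariants are among those of Example~\ref{ex:w}. In all these cases
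$V\cong\Wc^k(\g)$ by Theorem~\ref{thm:uniq}.

We call the algebras of the remaining irreducible types sporadic. The groups $H_3$ and $H_4$ have one class of reflections and
a stabilizer of type $I_2(5)$. So Theorem~\ref{thm:dih} leaves only $I_2(5)$, $I_2(8)$, $I_2(12)$, $H_3$ and $H_4$. Each has
at most two sets of central invariants, up to the diagram automorphism, and so at most two algebras. Conversely, any
tensor product of the listed algebras has a type $(\h,W)$.
\end{proof}

We turn to Theorem~\ref{thm:dih}. Since $V_1=0$, the algebra $V$ is generated by $L$ and an element $U$ of weight $m$ with
$L_1U=0$. For each mirror choose orthogonal coordinates $(\xi,t)$ such that the mirror is $\xi=0$ and
$\frac12(x,x)=\xi^2+t^2$. Put
\[
a=(1-c_s(V))/24,\qquad h_0=(2-c)/24.
\]

\begin{lem}\label{lem:hc}
There is a polynomial $w\in\CC[\h]^W$ whose top component is the symbol of $U$, such that for every mirror there is a
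$V$-module $M=M_0\oplus M_1\oplus\cdots$ over $\CC((t^{-1}))$ with the following properties.
\begin{enumerate}
\item[\rm(i)] $M_0$ is spanned by a vector $\vac$ with $L_0\vac=(t^2+a-h_0)\vac$ and $U_0\vac=w(\sqrt a,t)\vac$.
\item[\rm(ii)] The vectors $L_{-1}\vac$ and $U_{-1}\vac$ form a basis of $M_1$.
\item[\rm(iii)] There is a nonzero $\chi\in M_1$ with $L_1\chi=0$ and $U_0\chi=w(\sqrt{a+1},t)\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
We first construct local Miura transformations. Put $\pi=\pi(\h)$. For $x\ne0$ let $\pi_x\subset\wh\pi$ consist of the
series in which the coefficient of each monomial in $J',J'',\dots$ is a convergent series in $J$. We regard these coefficients
as germs of functions of $x+J$. By Wick's theorem the operations are bidifferential in each order, so they preserve $\pi_x$.

If $x$ is regular, put $B_x=\pi_x$. If $x\in\h^s$, let $J_1$ be the normal generator and $y$ the tangential one. The element
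$v=\frac12J_1^2+qJ_1'$ with $1-12q^2=c_s(V)$ generates a Virasoro algebra $\Vir$. Let $B_x$ be the intersection of $\pi_x$ with the
completion of $\Vir\ot\pi(\h^s)$.

In both cases $\gr B_x$ is the stalk of $\Ac$. Indeed, on a mirror $v_{(-1)}$ acts on $\pi_x/F^N$ as multiplication by
$\frac12J_1^2$ plus a differential operator raising the filtration. Its resolvent is a finite Neumann series, so by Cauchy's
formula $f(v_{(-1)},y)$ preserves $\pi_x$ for each convergent $f$. This lifts every germ of $\Ac$. Conversely, a formal
differential polynomial in $v,y$ which is convergent in terms of $J$ is itself convergent.

Lemmas~\ref{lem:loc} and~\ref{lem:lift}, together with \eqref{diff}, now give a homomorphism $\mu:V\to B_x$ acting on symbols by
Taylor expansion at $x$. For regular $x$, Lemma~\ref{lem:loc} also shows that any two such homomorphisms differ, modulo any $F^N$,
by a product of automorphisms $\exp b_{(0)}$ with $b\in\pi_x$.

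Next we use modes on the cylinder. Zhu's change of coordinate \cite[Sec.~4.2]{z} is an operator $\rho$ such that $\rho-1$ lowers
weights. On a graded module let $b[n]$ be the mode of $\rho(b)$ which lowers degrees by $n$. In terms of the $b[n]$, the module axioms
involve the products of the vertex algebra but not its grading \cite{li:f}. So we may pull graded modules back along homomorphisms
which do not preserve weights. We have $L[0]=L_0-c/24$, $(\di b)[0]=0$ and $(b_{(0)}b')[0]=\big[b[0],b'[0]\big]$.

For $b\in\pi_n$ let $\sum_j\gamma_j(b)(p)$ be the eigenvalue of $b[0]$ on the highest vector of the Fock module of momentum $p$, with
$\gamma_j(b)$ homogeneous of degree $n-j$ in $p$. By Wick's theorem, $\gamma_j$ is a differential operator with constant coefficients
followed by the substitution $J=p$, $J'=J''=\dots=0$. It kills $F^{j+1}$ and all elements $b_{(0)}b'$, and $\gamma_0$ is the symbol map.
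For $b=\frac12J_1^2$ the eigenvalue is $\frac12p_1^2-\frac1{24}$.

For $b\in V_d$ consider the germ $\Gamma_j(b)=\gamma_j(\mu(b))$ at $x$. At regular points it does not depend on $\mu$. For any $x\ne0$, a
truncation of $\mu$ converges near $x$, and at nearby regular points it can be corrected to a homomorphism by terms of high order.
So the germs glue to a holomorphic function on $\h\setminus\{0\}$. This function is $W$-invariant, because $W$ acts on $\pi$ and commutes with the
$\gamma_j$. Let $\mu(b)_n$ be the component in $\pi_n$. For $\hbar\in\CC^*$ the map
\begin{equation}\label{muh}
b\mapsto\sum_n\hbar^{\,n-d}\mu(b)_n
\end{equation}
is a local Miura transformation at $x/\hbar$. Hence $\Gamma_j(b)$ is homogeneous of degree $d-j$. By Hartogs' theorem it is a polynomial,
and it is zero for $j>d$. Put $\Gamma=\sum_j\Gamma_j$ and $w=\Gamma(\rho^{-1}U)$.

At a regular point the image of $\mu$ is dense in $\wh\pi$, so $\mu(L)_{(0)}=\di$. It follows that $\mu(L)\equiv\frac12(x+J,x+J)$ modulo
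$\di\wh\pi$. Thus $\Gamma(L)=\xi^2+t^2-\frac1{12}$.

Finally, let $x$ be the point $(0,1)$ of the mirror, and treat $\hbar=t^{-1}$ in \eqref{muh} as a formal variable. Take the tensor product of
the Verma module of highest weight $0$ over $\Vir$ and the vacuum module over $\pi(\h^s)$. Extend scalars to $\CC((\hbar))$ and pull back along
\eqref{muh} to get $M$. The space $M_1$ has the basis $y_{-1}\vac$ and $\chi=v_{-1}\vac$, and $\chi$ is a singular vector. Eigenvalues of zero modes on
a highest vector of Virasoro weight $n$ can be computed in the Fock module with $\frac12p_1^2=n+a$. Taking $n=0$ and $n=1$ gives (i) and (iii).
For $b\in V_d$ with symbol $\bar b$ we have
\[
b_{-1}\vac=\hbar^{1-d}\big(\di_y\bar b(x)+O(\hbar)\big)\,y_{-1}\vac+\hbar^{2-d}\big(\di_v\bar b(x)+O(\hbar)\big)\,\chi.
\]
Both $(L,U)$ and $(v,y)$ are local coordinates on $X$, so (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dih}]
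We compute the trace of $U_0$ on $M_1$ in two ways. Write $h=t^2+a-h_0$ and $C=m(m-1)/2$. Let $w$ and $w'$ be the eigenvalues of $U_0$ on $\vac$ and
$\chi$. We have
\[
U_0L_{-1}\vac=wL_{-1}\vac+(m-1)U_{-1}\vac,\qquad L_1L_{-1}\vac=2h\vac,\qquad L_1U_{-1}\vac=mw\vac.
\]
So $U_{-1}\vac\equiv\frac{mw}{2h}L_{-1}\vac$ modulo $\chi$, and the trace is $w'+w+Cw/h$. On the other hand, $[U_0,U_{-1}]$ is a sum of modes of
fields of weights less than $2m$. Reordering modes does not increase the total weight of the fields, so no resulting term contains both $U_{-1}$ and
$U_0$. Hence the trace equals $2w$ plus a polynomial in $h$ which depends only on $V$.

Put $f(a,t)=\frac12(t+\sqrt{-a})^m+\frac12(t-\sqrt{-a})^m$. After rescaling $U$, the polynomial $w(\xi,t)$ is $\pm f(\xi^2,t)$ plus a fixed polynomial in
$\xi^2+t^2$. For even $m$ the two classes of mirrors have opposite signs. Comparing the traces we get
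\begin{equation}\label{key}
\pm\big(h\,f(a+1,t)-(h-C)f(a,t)\big)=\Phi(h),
\end{equation}
where the polynomial $\Phi$ is the same for all mirrors. It remains to solve this equation. We will use the identity
\begin{equation}\label{tan}
\tan\phi\,\tan\psi=\frac{1-z}{1+z},\qquad z=\frac{\cos(\phi+\psi)}{\cos(\phi-\psi)},
\end{equation}
and the following observation. Let $S$ be a set of at least two positive numbers. If $a\ne a'$ and the multisets $aS$ and $a'S$ differ in only one element, then
$aa'\ne0$ and $S$ is a geometric progression with ratio $(a'/a)^{\pm1}$.

\smallskip
{\it Odd $m$.} The left side of \eqref{key} is odd in $t$ and the right side is even, so both vanish. We have $f(a,t)=t\prod_j(t^2-a\tau_j)$, where
$\tau_j=\tan^2(j\pi/m)$ and $1\leqslant j<m/2$. Comparing roots gives
\[
\{(a+1)\tau_j\}\cup\{h_0-a\}=\{a\tau_j\}\cup\{h_0-a+C\}.
\]
So the $\tau_j$ form a geometric progression. By \eqref{tan}, $\tau_1\tau_3=\tau_2^2$ would force $\cos(4\pi/m)=0$. Hence $m=5$ and $\tau_j=5\mp2\sqrt5$.
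Now $(a+1)/a=9\mp4\sqrt5$, which gives $a=(-2\mp\sqrt5)/4$ and $h_0=(-11\mp5\sqrt5)/2$, as required.

\smallskip
{\it Even $m=2n$.} Let $a_1,a_2$ correspond to the two classes, and put $\si=a_1+a_2$ and $K=a_1-a_2$. With $t_i^2=z-a_i$, define polynomials in $z$ by
\[
F(z)=f(a_1,t_1)+f(a_2,t_2),\qquad G(z)=f(a_1+1,t_1)+f(a_2+1,t_2).
\]
Eliminating $\Phi$ from the two equations \eqref{key} gives
\begin{equation}\label{FG}
(z-h_0)\,G(z)=(z-h_0-C)\,F(z).
\end{equation}
Write $a_i=\xi_i^2$ and $\xi_i=\sqrt z\,\sin\phi_i$. Then $F=z^n(\cos m\phi_1+\cos m\phi_2)$, which vanishes when $\phi_1-\phi_2$ is an odd multiple of $\pi/m$.
It follows that the $n$ roots of $F$ are
\begin{equation}\label{roots}
\frac\si2+\frac{(\xi_1-\xi_2)^2\,\tau_j+(\xi_1+\xi_2)^2\,\tau_j^{-1}}4,\qquad
\tau_j=\cot^2\frac{(2j-1)\pi}{2m},\quad j=1,\dots,n.
\end{equation}
The roots of $G$ are given by the same formula, with the same $\si$ and with $\xi_i$ replaced by $\sqrt{a_i+1}$. Note that $\tau_j\tau_{n+1-j}=1$.

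Put $p_l=\sum_j\tau_j^{\,l}$ and $z_0=h_0-\si/2$. Subtract $\si/2$ from all the roots in \eqref{FG} and compare the sums of their squares and of their cubes. We get
\begin{equation}\label{pow}
\begin{aligned}
(\si+1)\,p_2&=(z_0+C)^2-z_0^2,\\
\tfrac14(3\si^2+6\si+4)\,p_3-\tfrac3{16}(p_3-p_1)K^2&=(z_0+C)^3-z_0^3.
\end{aligned}
\end{equation}
The first equation determines $h_0$. Since $p_3>p_1$, the second then says that $(c_1,c_2)$ lies on a certain conic. For $m=4,6$ this conic contains all the points
$(c(t),c(mt/2))$, by Example~\ref{ex:w}. These points fill a hyperbola, so there are no others.

Now let $m\geqslant8$ and put $D_j=\log(\tau_1/\tau_{j+1})$ and $\theta=\pi/2m$. By \eqref{tan} we have $D_2<2D_1$, since $\cos6\theta<\cos6\theta/\cos4\theta$. Likewise
$D_3-2D_1$ has the sign of
\[
2\cos^26\theta-2\cos8\theta=(1-\cos4\theta)(3-4\cos^24\theta),
\]
that is, the sign of $12-m$. In particular, the $\tau_j$ do not form a geometric progression. If $K=0$, then the roots of $F$ and $G$ are $a_1+a_1\tau_j$ and $a_1+(a_1+1)\tau_j$,
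which contradicts our observation. So $K\ne0$.

Write every root as $\si/2+K(\zeta+\zeta^{-1})/4$, and define $\al,\be$ by
\begin{equation}\label{ab}
\al+\al^{-1}=2\si/K,\qquad\be+\be^{-1}=2(\si+2)/K.
\end{equation}
By \eqref{roots}, equation \eqref{FG} becomes an identity in the group ring $\ZZ[\CC^*]$,
\begin{equation}\label{grp}
\big([\al]+[\al^{-1}]-[\be]-[\be^{-1}]\big)\sum_j[\tau_j]=[\zeta_1]+[\zeta_1^{-1}]-[\zeta_2]-[\zeta_2^{-1}]\ne0.
\end{equation}
Sum the coefficients along each ray from the origin. As $n>2$, we find that $\al/\be>0$, after inverting $\be$ if necessary. If $\al$ were not real, the terms on its ray would make
the $\tau_j$ a geometric progression. So $\al$ and $\be$ are real. Interchanging $a_1$ and $a_2$ if necessary, we take them positive.

We have $[\al]+[\al^{-1}]-[\be]-[\be^{-1}]=[\al^{-1}](1-[\al\be])(1-[\al/\be])$, and similarly on the right of \eqref{grp}. Writing $q^D$ for $[e^D]$, we obtain
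\[
1+q^{D_1}+\dots+q^{D_{n-1}}=\frac{(1-q^{\kappa_3})(1-q^{\kappa_4})}{(1-q^{\kappa_1})(1-q^{\kappa_2})},\qquad
\kappa_{1,2}=\big|\log\al\be^{\pm1}\big|,
\]
with all $\kappa_i>0$. The left side has a unique expansion as a product of integer powers of factors $1-q^D$ with $D>0$. If $D_j$ is not a sum of smaller numbers $D_i$, then
$1-q^{D_j}$ has exponent $-1$, so that $D_j\in\{\kappa_1,\kappa_2\}$. Hence $\{\kappa_1,\kappa_2\}=\{D_1,D_2\}$, and $D_3$ lies in the semigroup generated by $D_1$ and $D_2$. For
$m>12$ this fails because $D_3<2D_1$. For $m=10$ it fails because $2D_1<D_3=2D_2-D_1<D_1+D_2$.

So $m=8$ or $m=12$. Up to inversion and interchange, $\al=\tau_1/\sqrt{\tau_2\tau_3}$ and $\be=\sqrt{\tau_2/\tau_3}$. The two numbers in \eqref{ab} are therefore $14\pm8\sqrt2$ for $m=8$
and $6\sqrt3\pm8$ for $m=12$, in either order. Solving \eqref{ab} gives
\[
(\si+1,K)=\mp\big(7\sqrt2/8,\ \sqrt2/8\big)\qquad\text{and}\qquad(\si+1,K)=\mp\big(3\sqrt3/4,\ 1/4\big),
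\]
respectively. This yields $c_1$ and $c_2$. The values of $c$ follow from \eqref{pow}, where $p_2=644$ and $p_2=3366$.
\end{proof}

\section{Simple algebras with two generators}\label{sec:two}

Let $V$ be freely generated by $L$ and an element $U$ of weight $m\geqslant3$. It is Poisson commutative, since $L$ is Poisson central in $R$. Theorem~B follows from
Theorems~\ref{thm:weyl}, \ref{thm:uniq} and~\ref{thm:dih}, Example~\ref{ex:w} and the next result.

\begin{thm}\label{thm:simple}
If $V$ is simple, then its Killing form is nondegenerate.
\end{thm}

\begin{proof}
After adding a multiple of $L^{m/2}$ to $U$ when $m$ is even, we have $g(U,U)=\kappa L^{m-1}$ and $\det g=2\kappa L^m-m^2U^2$. As $\det g\ne0$, the bracket of $A$ is determined by $g$
\cite{dn}. If $\kappa\ne0$, then rescaling $U$ shows that $V$ has type $I_2(m)$. So suppose that $\kappa=0$. Then $\{U_\la U\}=0$, and we will reach a contradiction.

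For reasons of weight, each term of $[L_\la U]$ and $[U_\la U]$ has at most one factor $\di^nU$. Define the {\em drop} of a term as the number of arguments of the bracket equal to $U$, minus
the number of such factors. If no term had positive drop, the monomials containing a factor $\di^nU$ would span a proper ideal. Let $k>0$ be the minimum of $(n-1)/j$ over the terms of order $n$ and
drop $j>0$. Among all generators $U$ with the given symbol, choose one with the largest $k$.

Filter $V$ by giving $\di^nL$ degree $n$ and $\di^nU$ degree $n+k$. The analogue of \eqref{filt} holds, and the associated graded algebra is a Poisson vertex algebra with
\[
\{L_\la L\}=(\di+2\la)L,\qquad\{L_\la U\}=(\di+m\la)U+\phi,\qquad\{U_\la U\}=T+S.
\]
Here $T$ is linear in $U$ and its derivatives, while $\phi$ and $S$ do not involve $U$. The orders of $\phi$, $T$, $S$ are $k+1$, $k+1$, $2k+1$, and they are not all zero.

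Invert $L$. The operators $L_{(n)}$ with $n\geqslant2$ generate an action of the formal changes of coordinate tangent to the identity. This action is simply transitive on the jets of $L$ with a
given nonzero value. So there is a unique invariant of the form $\wh U=U+Z$, where $Z\in\CC[L^{\pm1},L',L'',\dots]$ has order $k$ and weight $m$. We claim that $\{\wh U_\la\wh U\}=0$.

Put $M=m-1$ and $J=\sqrt{2L}$. For test functions $f,g$ write $\{\int f\wh U,\int g\wh U\}=\wh T(f,g)+\wh S(f,g)$, with the terms of degrees one and zero in $\wh U$. Both are invariant under changes of
coordinate, where $J$, $\wh U$ and the test functions are densities of weights $1$, $m$ and $-M$. So they are determined by their values at $J=1$,
\[
\wh T(f,g)=\int\wh U\;t(\di_1,\di_2)(f\ot g),\qquad\wh S(f,g)=\be\int f\,\di^{2k+1}g.
\]
Here $t$ is a skew-symmetric homogeneous polynomial of degree $n=k+1$. Both expressions vanish unless $k$ is an integer, so we assume that $n\geqslant2$ is an integer.

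At $J=1$ the flow of $\int h\wh U$ changes $J$ by $m\wh Uh'+M\wh U'h$. A variation of $J$ by $\xi'$ is a Lie derivative along $\xi\di$, and by invariance it can be moved to the other arguments. Take test
functions $e^{\la z},e^{\mu z},e^{\nu z}$, and let $\sum_\cyc$ denote the sum over cyclic permutations of $\la,\mu,\nu$. The part of the Jacobi identity quadratic in $\wh U$, evaluated on $e^{\rho_1z}$ and
$e^{\rho_2z}$, reads
\begin{equation}\label{quad}
\sum_{i=1,2}\ \sum_\cyc\,(m\nu+M\rho_i)\,p(\la,\mu;\nu+\rho_i)=0\qquad\text{for}\quad\la+\mu+\nu+\rho_1+\rho_2=0,
\end{equation}
where
\[
\eta\,p(\la,\mu;\eta)=(\la-M\eta)\,t(\la+\eta,\mu)+(\mu-M\eta)\,t(\la,\mu+\eta)+(M\eta-\la-\mu)\,t(\la,\mu).
\]
The part linear in $\wh U$ reads
\begin{equation}\label{lin}
\sum_\cyc t(\la,\mu)\,t(\la+\mu,\nu)=\be\,E_{2n-1},
\end{equation}
where
\[
E_l=\sum_\cyc\big(\nu-M\la-M\mu\big)\Big(M(\mu^l-\la^l)+\frac{\la\mu^l-\mu\la^l}{\la+\mu}\Big),\qquad
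E_l\big|_{\nu=0}=(1-m^2)(\la\mu^l-\mu\la^l).
\]

Put $e=t(1,0)$ and $\tau=t(-1,1)$, so that $\tau=0$ for even $n$. For $\rho_1=0$, equation \eqref{quad} becomes
\begin{equation}\label{ce}
m^2\sum_\cyc\big((\mu-\la)\,t(\la+\mu,\nu)+(\nu-\la-\mu)\,t(\la,\mu)\big)=\tau E_n.
\end{equation}
Setting also $\nu=0$ gives
\[
m^2e\,(\mu-\la)\big((\la+\mu)^n-\la^n-\mu^n\big)=\tau(1-m^2)(\la\mu^n-\mu\la^n).
\]
If $n\ne3$, this forces $e=\tau=0$; for $n\geqslant4$ compare the coefficients of $\la^2\mu^{n-1}$. If $n=3$, it says that $3m^2e=\tau(1-m^2)$. In that case \eqref{lin} at $\nu=0$ shows that
$e\,(\la+\mu)\,t(\la,\mu)$ is a multiple of $\la^4-\mu^4$. If $e\ne0$, then $t=e(\la-\mu)(\la^2+\mu^2)$ and $\tau=-4e$, whence $m^2=4$, which is excluded. So $e=\tau=0$ in all cases.

Differentiating \eqref{ce} in $\nu$ at $\nu=0$ now shows that $t$ is a multiple of
\[
(\la-\mu)\big((\la+\mu)^{n-1}-\la^{n-1}-\mu^{n-1}\big).
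\]
For odd $n$, the condition $\tau=0$ gives $t=0$. For even $n$, take $\nu=0$, $\mu=-\la$ and $\rho_1=-\rho_2=1$ in \eqref{quad}. We get $(m^2-1)\la\,\big(q(\la)+q(-\la)\big)=0$, where $q(\la)=t(1-\la,\la)$. Since also
$q(1-\la)=-q(\la)$, the polynomial $q$ is periodic and odd, so again $t=0$. Finally $\be=0$ by \eqref{lin}. This proves the claim.

It remains to show that $Z$ is a polynomial. Define a differential operator $D=\sum b_j\di^j$ by letting $Df$ be the variational derivative of $\int fZ$ in $L$. By the claim, the coefficients of $T$ are, up to sign and
integration by parts, those of
\[
(Df)\,g'-M(Df)'g-(Dg)f'+M(Dg)'f.
\]
So this expression has polynomial coefficients. Suppose that $b_j$ is the highest coefficient of $D$ which is not a polynomial. Modulo polynomials, the coefficient of $f^{(j+1)}g$ is $-Mb_j$ for $j\geqslant1$ and $-mb_0$ for
$j=0$, which is impossible. Thus $D$ has polynomial coefficients. The same then holds for its adjoint, so $\di Z/\di L$ is a polynomial, and hence so is $Z$.

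We can therefore lift $\wh U$ to a generator of $V$ with the same symbol as $U$. For this generator $\phi=T=S=0$, which contradicts the maximality of $k$.
\end{proof}

\begin{example}\label{ex:deg}
The Virasoro algebra can be extended by mutually commuting primary fields of any weights. These algebras are freely generated and Poisson commutative, but they are not simple and their Killing forms are degenerate. The
algebra of \cite{zd}, with
\[
[L_\la U]=(\di+2\la)U+\tfrac{c}{12}\la^3,\qquad[U_\la U]=0,\qquad c\ne0,
\]
is simple and has a degenerate Killing form. It is the solution with $m=2$ and $n=3$ that appeared in the last proof.
\end{example}

\begin{remark}
We do not know whether Theorem~\ref{thm:simple} extends to all simple, freely generated, Poisson commutative algebras with $V_1=0$ and $V_2=\CC L$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{a}
T. Arakawa, {\it Introduction to W-algebras and their representation theory}, {\tt arXiv:1605.00138}.

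\bibitem{am}
T. Arakawa and A. Molev, {\it Explicit generators in rectangular affine $\Wc$-algebras of type $A$}, Lett. Math. Phys. {\bf107} (2017), 47--59.

\bibitem{bdk}
B. Bakalov, A. De Sole and V. G. Kac, {\it Computation of cohomology of Lie conformal and Poisson vertex algebras}, Selecta Math. {\bf26} (2020), no.~50.

\bibitem{bfk}
R. Blumenhagen, M. Flohr, A. Kliem, W. Nahm, A. Recknagel and R. Varnhagen, {\it W-algebras with two and three generators}, Nucl. Phys. B {\bf361} (1991), 255--289.

\bibitem{b}
P. Bouwknegt, {\it Extended conformal algebras}, Phys. Lett. B {\bf207} (1988), 295--299.

\bibitem{bs}
P. Bouwknegt and K. Schoutens, {\it W-symmetry in conformal field theory}, Phys. Rep. {\bf223} (1993), 183--276.

\bibitem{bw}
P. Bowcock and G. M. T. Watts, {\it On the classification of quantum W-algebras}, Nucl. Phys. B {\bf379} (1992), 63--95.

\bibitem{dms}
L. Degiovanni, F. Magri and V. Sciacca, {\it On deformation of Poisson manifolds of hydrodynamic type}, Comm. Math. Phys. {\bf253} (2005), 1--24.

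\bibitem{dk}
A. De Sole and V. G. Kac, {\it Freely generated vertex algebras and non-linear Lie conformal algebras}, Comm. Math. Phys. {\bf254} (2005), 659--694.

\bibitem{dlz}
B. Dubrovin, S.-Q. Liu and Y. Zhang, {\it Frobenius manifolds and central invariants for the Drinfeld--Sokolov bihamiltonian structures}, Adv. Math. {\bf219} (2008), 780--837.

\bibitem{dn}
B. A. Dubrovin and S. P. Novikov, {\it Hamiltonian formalism of one-dimensional systems of hydrodynamic type and the Bogolyubov--Whitham averaging method}, Soviet Math. Dokl. {\bf27} (1983), 665--669.

\bibitem{ehh}
W. Eholzer, A. Honecker and R. H\"ubel, {\it How complete is the classification of W-symmetries?}, Phys. Lett. B {\bf308} (1993), 42--50; {\tt arXiv:hep-th/9302124}.

\bibitem{fl}
V. A. Fateev and S. L. Lukyanov, {\it The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry}, Internat. J. Modern Phys. A {\bf3} (1988), 507--520.

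\bibitem{fort}
L. Feh\'er, L. O'Raifeartaigh, P. Ruelle and I. Tsutsui, {\it On the completeness of the set of classical W-algebras obtained from DS reductions}, Comm. Math. Phys. {\bf162} (1994), 399--431.

\bibitem{fb}
E. Frenkel and D. Ben-Zvi, {\it Vertex algebras and algebraic curves}, second edition, AMS, Providence, RI, 2004.

\bibitem{g}
E. Getzler, {\it A Darboux theorem for Hamiltonian operators in the formal calculus of variations}, Duke Math. J. {\bf111} (2002), 535--560.

\bibitem{h}
C. Hertling, {\it Frobenius manifolds and moduli spaces for singularities}, Cambridge University Press, 2002.

\bibitem{kl}
S. Kanade and A. R. Linshaw, {\it Universal two-parameter even spin $\Wc_\infty$-algebra}, Adv. Math. {\bf355} (2019), 106774.

\bibitem{kw}
H. G. Kausch and G. M. T. Watts, {\it A study of W-algebras using Jacobi identities}, Nucl. Phys. B {\bf354} (1991), 740--768.

\bibitem{li:av}
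H. Li, {\it Abelianizing vertex algebras}, Comm. Math. Phys. {\bf259} (2005), 391--411.

\bibitem{li:f}
H. Li, {\it Vertex $F$-algebras and their $\phi$-coordinated modules}, J. Pure Appl. Algebra {\bf215} (2011), 1645--1662.

\bibitem{l}
A. R. Linshaw, {\it Universal two-parameter $\Wc_\infty$-algebra and vertex algebras of type $\Wc(2,3,\dots,N)$}, Compos. Math. {\bf157} (2021), 12--82.

\bibitem{lz}
S.-Q. Liu and Y. Zhang, {\it Bihamiltonian cohomologies and integrable hierarchies I: a special case}, Comm. Math. Phys. {\bf324} (2013), 897--935.

\bibitem{mr}
R. A. E. Mendes and M. Radeschi, {\it Laplacian algebras, manifold submetries and the Inverse Invariant Theory Problem}, Geom. Funct. Anal. {\bf30} (2020), 536--573.

\bibitem{o}
P. J. Olver, {\it Applications of Lie groups to differential equations}, second edition, Springer, New York, 1993.

\bibitem{s}
G. Scheja, {\it Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. {\bf144} (1961), 345--360.

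\bibitem{zd}
W. Zhang and C. Dong, {\it W-algebra $W(2,2)$ and the vertex operator algebra $L(\frac12,0)\ot L(\frac12,0)$}, Comm. Math. Phys. {\bf285} (2009), 991--1004.

\bibitem{z}
Y. Zhu, {\it Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. {\bf9} (1996), 237--302.

\end{thebibliography}
\end{document}
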